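\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bn}{\overline{\nabla}}
\newcommand{\hB}{\widehat{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title[The asymptotic Plateau problem with arbitrary boundary]{The asymptotic Plateau problem in hyperbolic space with arbitrary boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed embedded $C^1$ hypersurface $\Gamma$ of the ideal boundary of $\HH^{n+1}$ bounds a hypersurface with $\sigma_k(\kappa)=\sigma$ which is smooth outside a compact set of Hausdorff dimension at most $n-k-1$. This holds for all $2\leq k\leq n$ and all $\sigma\in(0,\binom nk)$. The main step is a curvature estimate, valid off a small set, that requires no gradient bound. For $k<n$, earlier existence theorems assume that $\Gamma$ is mean convex.
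\end{abstract}

\maketitle

\section{Introduction}

Fix a closed embedded hypersurface $\Gamma$ of the sphere at infinity $\partial_\infty\HH^{n+1}$. The asymptotic Plateau problem for the $k$-th curvature is to span $\Gamma$ by a complete hypersurface $\Sigma\subset\HH^{n+1}$ with
\begin{align}\label{main}
\sigma_k(\kappa)=\sigma,\quad \partial_\infty\Sigma=\Gamma.
\end{align}
Here $\sigma_k(\kappa)$ is the $k$-th elementary symmetric function of the principal curvatures. The constant $\sigma$ lies between $0$ and $\binom nk$, which are the values of $\sigma_k$ on hyperplanes and on horospheres.

In the two extreme cases, no condition on the shape of $\Gamma$ is needed. For $k=1$, Anderson \cite{A} (when $\sigma=0$) and Tonegawa \cite{T} obtained solutions by minimization, and geometric measure theory shows that they are smooth outside a set of dimension at most $n-7$. For $k=n$, the solutions are convex and smooth, by Labourie \cite{L}, Rosenberg and Spruck \cite{RS} and Guan, Spruck and Xiao \cite{GSX}. For $1<k<n$, Guan and Spruck \cite{GS} solved \eqref{main} when $\Gamma$ bounds a mean convex domain of $\R^n$ and $\sigma$ is not too small. The restriction on $\sigma$ was removed by Lu \cite{Lu} for $k=n-1$, by B. Wang \cite{W1,W2} for $k=2$ and $k=n-2$, and by Mei and Yan \cite{MY} for all $k$; see also \cite{W3}.

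All of these results for $1<k<n$ rest on mean convexity. It makes $\Sigma$ a vertical graph with bounded gradient, and the curvature estimates depend on that bound. For general $\Gamma$ one cannot expect a graph, and in high dimensions one expects singularities. What is needed is a partial regularity theory for \eqref{main}. The equation is fully nonlinear and not uniformly elliptic, and for $k\geq3$ Pogorelov-type examples show that its local Lipschitz solutions should not be expected to be smooth.

\medskip

In this paper we develop such a theory and use it to remove the condition on $\Gamma$. Throughout, $2\leq k\leq n$.

We need some notation. A hypersurface is \emph{admissible} if its principal curvatures lie in the G\aa rding cone $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. We approximate $\Sigma\times\R$ by steep graphs $\{t=u(x)\}$ in $\HH^{n+1}\times\R$, oriented so that concave functions have nonnegative curvatures. On such a graph, put
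\begin{align*}
\Theta=(1+|Du|^2)^{-1/2},\qquad J=1+\sigma_1+\dots+\sigma_{k-1}.
\end{align*}
Let $D$ be $\HH^{n+1}$ or an open ball in it, and let $\psi_0>0$ be smooth on $D$. Let $G_i$ be admissible graphs of smooth functions $u_i$, such that each compact subset of $D$ lies in the domain of $u_i$ for large $i$. We call $G_i$ a \emph{cylindrical sequence for $\psi_0$} if
\begin{enumerate}
\item[(i)] $\sigma_k(\kappa)=\psi_i(x,t)$ on $G_i$, where $\partial_t\psi_i\leq0$ and $\psi_i\to\psi_0$ in $C^\infty_{\rm loc}(D\times\R)$;
\item[(ii)] the closed sets $\{t\leq u_i\}$ and $\{t\geq u_i\}$ converge, locally in the Hausdorff sense, to products $E\times\R$ and $E^*\times\R$;
\item[(iii)] $\int_{G_i\cap\mathcal K}\Theta J\to0$ for each compact $\mathcal K\subset D\times\R$.
\end{enumerate}
Then $G_i$ converges to $\Sigma\times\R$, where $\Sigma=E\cap E^*$. We call $\Sigma$ the \emph{base} of the sequence.

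Our first theorem is the curvature estimate. Dimension means Hausdorff dimension, and a set of negative dimension is empty.

\begin{theo}\label{theo-estimate}
Let $G_i$ be a cylindrical sequence over $\HH^{n+1}$ for a constant $\sigma>0$. Suppose that outside some compact set its base $\Sigma$ is a smooth admissible hypersurface. Then there is a compact set $Z\subset\Sigma$ with
\begin{align*}
\dim Z\leq n-k-1
\end{align*}
such that, for each compact $\mathcal K\subset(\HH^{n+1}\setminus Z)\times\R$,
\begin{align*}
\limsup_{i\to\infty}\ \sup_{G_i\cap\mathcal K}|\kappa|<\infty .
\end{align*}
\end{theo}

It leads to the following existence theorem.

\begin{theo}\label{theo-exist}
Let $2\leq k\leq n$ and $\sigma\in(0,\binom nk)$. Let $\Gamma\subset\partial_\infty\HH^{n+1}$ be any closed embedded $C^1$ hypersurface, connected or not. Then there are a closed set $E\subset\HH^{n+1}$, whose boundary $\Sigma$ satisfies $\partial_\infty\Sigma=\Gamma$, and a compact set $Z\subset\Sigma$ with $\dim Z\leq n-k-1$, such that $\Sigma\setminus Z$ is dense in $\Sigma$ and is a smooth embedded admissible hypersurface with
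\begin{align*}
\sigma_k(\kappa)=\sigma .
\end{align*}
\end{theo}

The equation also holds across $Z$ in the viscosity sense of Lemma \ref{limit} (2), (3). For $k=2$, the theorem says that every $\Gamma$ bounds a hypersurface of any prescribed constant scalar curvature in $(-n(n-1),0)$, smooth outside a compact set of codimension at least three.

We do not claim that the bound on $\dim Z$ is optimal, and we do not prove that $Z$ can be nonempty. On a cone over a product of two spheres with $\sigma_k=0$, the radial Jacobi fields are $r^\gamma$ with $\gamma^2+(n-k-1)\gamma+(n-k)=0$. These exponents are real when $n-k\geq6$, which suggests that the optimal bound is $n-k-6$.

\medskip

The proof has three parts. First, the term $\sum_i\sigma_{k-1}(\kappa|i)\kappa_i^2$ is, up to harmless errors, spread over at least $k+1$ principal directions. As a result, the gradient bound in the Pogorelov-type estimates of Chou and X.-J. Wang \cite{CW} and Sheng, Urbas and X.-J. Wang \cite{SUW} can be replaced by the condition that the Gauss map stays near a great $k$-sphere. Second, we prove an $\epsilon$-regularity theorem for this condition, and deduce by Federer's dimension reduction that it fails only on a small set $S$. Third, a global argument shows that no singularities of Pogorelov type issue from $S$.

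The approximation by graphs is modelled on the treatment of Jang's equation by Schoen and Yau \cite{SY} and Eichmair \cite{E}. The $\epsilon$-regularity theorem is a fully nonlinear counterpart of Bellettini's De Giorgi iteration \cite{B} for the tilt function of Schoen and Simon \cite{SS}. For minimal hypersurfaces, generalized tilt inequalities were used by G. Wang and Zhang \cite{WZ}.

\medskip

Section 2 contains the algebraic and geometric preliminaries. Section 3 gives the Pogorelov-type estimate, Section 4 the integral estimates, and Section 5 the construction of cylindrical sequences. Theorems \ref{theo-estimate} and \ref{theo-exist} are proved in Section 6.

\section{Preliminaries}

Put $N=n+1$, so that $k<N$. For $\kappa\in\Gamma_k\subset\R^N$ we always assume $\kappa_1\geq\dots\geq\kappa_N$. We write $(\kappa|i)$ for $\kappa$ with $\kappa_i$ deleted, and set
\begin{align*}
F^{ii}=\sigma_{k-1}(\kappa|i),\qquad V=\sum_iF^{ii}\kappa_i^2,\qquad V_0=\sigma_{k-1}\kappa_k^2 .
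\end{align*}
In this section $c$ and $C$ are positive constants depending only on $n$. The following facts are standard; see \cite{LT,Wa}.

\begin{lemm}\label{standard}
Let $\kappa\in\Gamma_k$ and $0\leq j\leq k-1$. Then
\begin{enumerate}
\item $(\kappa|i)\in\Gamma_{k-1}$, $\kappa_k>0$, and $|\kappa_i|\leq N\kappa_k$ for $i\geq k$;
\item $c\,\kappa_1\cdots\kappa_j\leq\sigma_j\leq C\kappa_1\cdots\kappa_j$;
\item $\sigma_j(\kappa|i)\geq c\,\sigma_j$ for $i>j$;
\item $F^{11}\leq\dots\leq F^{NN}$ and $F^{11}\kappa_1\geq c\,\sigma_k$.
\end{enumerate}
\end{lemm}

In particular $V_0\leq CV$. The next lemma is the algebraic basis of the paper.

\begin{lemm}\label{spread}
Let $\kappa\in\Gamma_k$.
\begin{enumerate}
\item $F^{ii}\kappa_i^2\geq cV_0$ for $i\leq k$. If $\kappa_k^k>2\sigma_k$, this also holds for $i=N$.
\item $F^{ii}\kappa_i^2\leq\sigma_k|\kappa_i|+CV_0$ for all $i$, and $V\leq(k-1)\sigma_k\kappa_1+CV_0$.
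\item $\prod_i\big(\sum_{j<k}\sigma_j(\kappa|i)\big)\geq cJ^{N-1}$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The case $i=k$ is Lemma \ref{standard} (3). For $i<k$, put $a=\sigma_{k-2}(\kappa|ik)>0$ and $b=\sigma_{k-1}(\kappa|ik)$. Then $F^{ii}=a\kappa_k+b$ and $F^{kk}=a\kappa_i+b$. If $b\geq0$, then $F^{ii}\kappa_i\geq F^{kk}\kappa_k$, which suffices. Suppose $b<0$. Newton's inequality gives
\begin{align*}
F^{ii}F^{kk}=a\sigma_k+b^2-a\,\sigma_k(\kappa|ik)\geq b^2/k .
\end{align*}
Hence $a\kappa_k=F^{ii}+|b|\leq C\sqrt{F^{ii}F^{kk}}$. Since $F^{kk}\leq a\kappa_i$, we get $F^{kk}\kappa_k^2\leq CF^{ii}\kappa_i^2$.

If $\kappa_N\geq-\theta\kappa_k$, each negative monomial of $\sigma_k$ is at least $-\theta\kappa_1\cdots\kappa_k$. For small $\theta=\theta(n)$ this gives $2\sigma_k\geq\kappa_k^k$. So $\kappa_k^k>2\sigma_k$ forces $|\kappa_N|\geq\theta\kappa_k$, and Lemma \ref{standard} (3) applies.

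(2) For $i\geq k$ we have $F^{ii}\kappa_i^2\leq CV_0$. For $i<k$, use $F^{ii}\kappa_i=\sigma_k-\sigma_k(\kappa|i)$ and $\kappa_i|\sigma_k(\kappa|i)|\leq C\kappa_1\cdots\kappa_{k-1}\kappa_k^2$.

(3) Let $l$ be the number of indices $i\leq k-1$ with $\kappa_i\geq1$. Then $J$ is comparable to $\kappa_1\cdots\kappa_l$. For $i>l$ we have $\sigma_l(\kappa|i)\geq cJ$. For $i\leq l$, Lemma \ref{standard} (2) applied to $(\kappa|i)$ gives $\sigma_{l-1}(\kappa|i)\geq cJ/\kappa_i$. Now multiply.
\end{proof}

We turn to the geometry. Write $M=\HH^{n+1}$. Let $|x|$ be the distance from a fixed origin of $M$, and put $\rho=\cosh|x|$. Balls in $M$ are denoted by $B_r(x)$, or by $B_r$ if centered at the origin. Balls in $M\times\R$ are denoted by $\hB_r(p)$, and $\bn$ is the connection of $M\times\R$.

Let $G\subset M\times\R$ be an admissible graph. It has dimension $N$. Let $\nu$ be its upward unit normal, $A=(h_{ij})=\bn\nu$ its second fundamental form, and $e_i$ its principal directions. Then $\Theta=\<\nu,\partial_t\>$. Put $\tau=\partial_t-\Theta\nu$. For any ambient function $\varphi$,
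\begin{align}\label{basic}
\nabla\Theta=A\tau,\qquad\nabla\tau=-\Theta A,\qquad\nabla^2\varphi=\bn^2\varphi-\varphi_\nu A .
\end{align}
The Newton tensors are $T_0=I$ and $T_j=\sigma_jI-T_{j-1}A$. Their eigenvalues are $\sigma_j(\kappa|i)$, and $\tr(T_jA)=(j+1)\sigma_{j+1}$. Terms with negative index are zero. By Lemma \ref{standard}, $|T_jA|$ is comparable to $\kappa_1\cdots\kappa_{j+1}$ for $j\leq k-1$. In particular,
\begin{align}\label{TA}
|T_jA|\leq C\sigma_{j+1}\ \ (j\leq k-2),\qquad |T_{k-1}A|\leq C\sqrt{V_0\sigma_{k-1}} .
\end{align}
Since $\sigma_j(\kappa|i)=\sigma_j-\kappa_i\sigma_{j-1}(\kappa|i)$ and $-\kappa_i\leq N\kappa_{j+1}$, we also have
\begin{align}\label{Tupper}
0<T_j\leq\Big(\sigma_j+C\sqrt{\sigma_{j-1}|T_jA|}\Big)I\qquad(j\leq k-1).
\end{align}

The Codazzi equation in $M\times\R$ reads $h_{ijl}-h_{ilj}=\pm\Theta(\tau_l\delta_{ij}-\tau_j\delta_{il})$, where the sign will not matter. It gives
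\begin{align}\label{divT}
\dv T_j=\pm(N-j)\Theta\,T_{j-1}\tau .
\end{align}
The commutator formula is
\begin{align}\label{comm}
h_{11ii}=h_{ii11}+\kappa_1^2\kappa_i-\kappa_1\kappa_i^2+O(1+\kappa_1).
\end{align}
Since $\bn^2\rho=\rho\,g_M$ and $j\leq N-2$, Lemma \ref{standard} (3) gives
\begin{align}\label{rho}
\tr(T_j\bn^2\rho)=\rho\sum_i\sigma_j(\kappa|i)(1-\tau_i^2)\geq c\,\sigma_j\qquad(j\leq k-1).
\end{align}

Suppose now that $\sigma_k=\psi(x,t)$ on $G$. Write $Lw=\sum F^{ii}w_{ii}$ and $|\nabla w|_F^2=\sum F^{ii}w_i^2$. Differentiating \eqref{basic} and the equation, we obtain
\begin{align}\label{LTheta}
L\Theta=-V\Theta+\psi_t+O\big(\Theta(|\bn\psi|+\sigma_{k-1})\big).
\end{align}
In the same way, for an ambient vector field $W$ and with constants depending on $\|W\|_{C^2}$,
\begin{equation}\label{LW}
\begin{split}
\<W,\nu\>_i&=\kappa_i\<W,e_i\>+O(1),\\
L\<W,\nu\>&=-V\<W,\nu\>+O\big(|\bn\psi|+\sigma_{k-1}+\sqrt{V_0\sigma_{k-1}}\big).
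\end{split}
\end{equation}
In the upper half-space model, $x_{n+1}\partial_1,\dots,x_{n+1}\partial_{n+1},\partial_t$ is an orthonormal frame with bounded covariant derivatives. We use it to identify all tangent spaces with $\R^{N+1}$. Thus $\nu$ is a map into $\Sp^N$, and \eqref{LW} applies to its components. A subspace of $\R^{N+1}$ and the orthogonal projection onto it are denoted by the same letter.

We shall often multiply the ambient metric by $r^{-2}$, with $0<r\leq1$. The error terms due to the ambient curvature and to the frame then gain at least a factor $r$, so the constants in \eqref{divT}, \eqref{LTheta} and \eqref{LW} are uniform in $r$.

We finish with a Sobolev inequality. For $0<\delta\leq1$ put
\begin{align*}
\cT_\delta=\sum_{j<k}\delta^{-j}T_j,\qquad J_\delta=\sum_{j<k}\delta^{-j}\sigma_j .
\end{align*}

\begin{lemm}\label{sobolev}
Let $w\geq0$ be Lipschitz, with compact support in $G\cap\hB_1(p)$. Then, in the original metric and in each rescaled one,
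\begin{align*}
\Big(\int J_\delta w^{\frac N{N-1}}\Big)^{\frac{N-1}N}\leq C\int|\cT_\delta\nabla w|+w\big(J_\delta+\delta^{1-k}\sigma_k+|\dv\cT_\delta|\big).
\end{align*}
\end{lemm}

\begin{proof}
Let $\mathcal D$ be a compact connected $N$-dimensional submanifold of a Euclidean space, with conormal $\mathbf n$ and second fundamental form $\mathrm{II}$. Let $B$ be a smooth positive definite symmetric tensor on $\mathcal D$, and put $h=|\dv B|+|\<B,\mathrm{II}\>|$. Then
\begin{align}\label{MS}
\Big(\int_{\mathcal D}(\det B)^{\frac1{N-1}}\Big)^{\frac{N-1}N}\leq C\Big(\int_{\mathcal D}h+\int_{\partial\mathcal D}|B\mathbf n|\Big).
\end{align}
This is the inequality of Serre \cite{Se}, Pham \cite{P} and Wu and Yi \cite{WY}. We recall its proof, which follows Brendle \cite{Br}. After multiplying $B$ by a constant, we can solve $\dv(B\nabla v)=(\det B)^{1/(N-1)}-h$ with $\<B\nabla v,\mathbf n\>=|B\mathbf n|$. For $|\xi|<1$, the function $v-\<\xi,\cdot\>$ has an interior minimum. There $\xi=\nabla v+y$ with $y$ normal, and $\nabla^2v-\<\mathrm{II},y\>\geq0$. By the arithmetic--geometric mean inequality, the Jacobian $\det(\nabla^2v-\<\mathrm{II},y\>)$ is at most $(\det B)^{1/(N-1)}$. The area formula gives $\int(\det B)^{1/(N-1)}\geq c$, which is \eqref{MS} in this normalization.

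Embed $\hB_2(p)$ isometrically in a Euclidean space. Apply \eqref{MS} to $B=(w+\epsilon)\cT_\delta$ with $w$ smooth, and let $\epsilon\to0$. Lemma \ref{spread} (3), applied to $\kappa/\delta$, gives $\det\cT_\delta\geq cJ_\delta^{N-1}$.
\end{proof}

\section{A Pogorelov-type estimate}

In this section $G$ is an admissible graph with $\sigma_k=\psi(x,t)$, and $\mathcal D$ is a compact subset of $G$ with boundary $\partial\mathcal D$. We assume that $\rho$, $1/\psi$ and the derivatives of $\psi$ up to order two are bounded by $K$ on $\mathcal D$. Constants depend on $n$ and $K$. Note that $\sigma_{k-1}\geq c$ by Maclaurin's inequality.

\begin{prop}\label{pog}
Let $\phi$ and $\eta$ be smooth functions on $\mathcal D$ with $|\phi|,|\eta|,|\nabla\eta|\leq K$, $|\phi_i|\leq K(1+|\kappa_i|)$, $L\eta\geq-K$ and
\begin{align}\label{phi}
L\phi\geq|\nabla\phi|_F^2+(1+K^{-1})V-k\sigma_k\kappa_1-K\sigma_{k-1}.
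\end{align}
Then there are constants $\beta$ and $C$ such that
\begin{align*}
\max_{\mathcal D}\eta_+^\beta\kappa_1\leq C+C\max_{\partial\mathcal D}\eta_+^\beta\kappa_1 .
\end{align*}
\end{prop}

\begin{proof}
Suppose that
\begin{align*}
\ln\kappa_1+\phi+\Lambda\rho+\beta\ln\eta
\end{align*}
has its maximum over $\{\eta>0\}$ at an interior point. It suffices to bound $\eta\kappa_1$ there, so we assume that $\eta\kappa_1$ is large. Let $I=\{i:|\kappa_i|\leq\kappa_1/3\}$. Choose a local vector field $\xi$ such that, at the maximum point,
\begin{align*}
\xi=e_1,\qquad\nabla_1\xi=\sum_{i\in I}\frac{h_{1i1}}{\kappa_1-\kappa_i}e_i,\qquad\nabla_l\xi=0\quad(l>1).
\end{align*}
We may replace $\ln\kappa_1$ by the smooth function $b=\ln(A(\xi,\xi)/|\xi|^2)\leq\ln\kappa_1$. It satisfies $b_i=h_{11i}/\kappa_1$ and
\begin{align*}
Lb=\frac1{\kappa_1}\sum_iF^{ii}h_{11ii}+\frac2{\kappa_1}\sum_{i\in I}\frac{F^{11}h_{1i1}^2}{\kappa_1-\kappa_i}-|\nabla b|_F^2 .
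\end{align*}
Differentiating the equation twice and using the concavity of $\sigma_k^{1/k}$, we get
\begin{align*}
\sum_iF^{ii}h_{ii11}\geq2\sum_{i\in I}\frac{F^{ii}-F^{11}}{\kappa_1-\kappa_i}h_{1i1}^2-C\kappa_1 .
\end{align*}
For $i\in I$ we have $2/(\kappa_1-\kappa_i)\geq3/(2\kappa_1)$, and $h_{1i1}=h_{11i}+O(1)$. Together with \eqref{comm}, this gives
\begin{align*}
Lb\geq k\sigma_k\kappa_1-V-C\sigma_{k-1}+\frac14\sum_{i\in I}F^{ii}b_i^2-\sum_{i\notin I}F^{ii}b_i^2 .
\end{align*}
By \eqref{phi} and \eqref{rho}, at the maximum point
\begin{align*}
0\geq{}&\frac VK+(c\Lambda-C)\sigma_{k-1}-C\Lambda-\frac{K\beta}\eta\\
&+\sum_{i\in I}F^{ii}\Big(\frac{b_i^2}4+\phi_i^2-\beta\frac{\eta_i^2}{\eta^2}\Big)+\sum_{i\notin I}F^{ii}\Big(\phi_i^2-b_i^2-\beta\frac{\eta_i^2}{\eta^2}\Big).
\end{align*}

The critical equation is $b_i+\phi_i+\Lambda\rho_i+\beta\eta_i/\eta=0$. It gives $\beta\eta_i^2/\eta^2\leq3\beta^{-1}(b_i^2+\phi_i^2+\Lambda^2\rho_i^2)$. With $\beta=12+\Lambda^2$, the first sum is therefore at least $-C\sigma_{k-1}$, where $C$ is independent of $\Lambda$. Fix $\Lambda$ so large that the terms in $\sigma_{k-1}$ have a nonnegative sum.

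For $i\notin I$, the critical equation gives $b_i=-\phi_i+O(1/\eta)$. As $\eta|\kappa_i|$ is large, the bracket in the second sum is at least $-C|\kappa_i|/\eta-C/\eta^2\geq-\kappa_i^2/(2K)$. Hence $V\leq C/\eta$. Since $V\geq F^{11}\kappa_1^2\geq c\kappa_1$, we conclude that $\eta\kappa_1\leq C$.
\end{proof}

The next lemma produces $\phi$ without a gradient bound.

\begin{lemm}\label{tilt}
There is $\delta_0=\delta_0(n)>0$ with the following property. If $P\subset\R^{N+1}$ has codimension $k+1$ and $|P\nu|\leq\delta_0$ on $\mathcal D$, then a constant multiple of $|P\nu|^2$ satisfies the assumptions on $\phi$ in Proposition \ref{pog}, with a larger $K$.
\end{lemm}

\begin{proof}
Any $k+1$ principal directions form, together with $\nu$, an orthonormal system of $k+2$ vectors, while $\dim P^\perp=k+1$. So the sum of $|Pe_i|^2$ over these directions is at least $1-\delta_0^2$. If $\kappa_k^k\leq2\sigma_k$, then $V_0\leq C\sigma_{k-1}$. By Lemma \ref{spread} (1), we therefore always have
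\begin{align*}
\sum_iF^{ii}\kappa_i^2|Pe_i|^2\geq c(n)V_0-C\sigma_{k-1}.
\end{align*}
Let $\phi=K_0|P\nu|^2$. By \eqref{LW},
\begin{align*}
L\phi-|\nabla\phi|_F^2\geq c(n)K_0V_0-(3K_0+8K_0^2)\delta_0^2V-C\sigma_{k-1}.
\end{align*}
By Lemma \ref{spread} (2), we can choose $K_0=K_0(n)$ so that $c(n)K_0V_0\geq\frac k{k-1}V-k\sigma_k\kappa_1$. Then choose $\delta_0\leq1/2$ with $(3K_0+8K_0^2)\delta_0^2\leq\frac1{2(k-1)}$.
\end{proof}

The cutoff $\eta$ comes from an admissible hypersurface of $M$. We use two standard facts. A quadratic form with eigenvalues in $\Gamma_{k+1}$ restricts on each hyperplane to a form in $\Gamma_k$. Also, $\tr(T_jB)>0$ whenever $B\in\Gamma_k$ and $j\leq k-1$, by G\aa rding's inequality.

\begin{lemm}\label{cutoff}
Let $\Sigma_0\subset M$ be a smooth admissible hypersurface through $x$. Let $d$ be the signed distance to it, increasing along its normal, and let $p=(x,t_0)$. There are $\Lambda,\theta,r_0>0$ such that, for $0<r\leq r_0$, the function
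\begin{align*}
\eta=d+\Lambda d^2+\theta\big(r^2-\dist(\cdot,p)^2\big)
\end{align*}
satisfies $\tr(T_j\bn^2\eta)\geq\theta\sigma_j$, $j\leq k-1$, on every admissible graph in $\hB_{3r_0}(p)$. Moreover, $\eta<0$ at the points of $\hB_{3r_0}(p)$ where $d\leq0$ and $\dist(\cdot,p)>r$.
\end{lemm}

\begin{proof}
At $p$, the Hessian of $d+\Lambda d^2$ has eigenvalues $(\kappa(\Sigma_0),2\Lambda,0)$. This vector is in $\Gamma_{k+1}$ for large $\Lambda$. So $\bn^2\eta-\theta I\in\Gamma_{k+1}$ near $p$ when $\theta$ is small. The last assertion holds once $3\Lambda r_0\leq1$.
\end{proof}

\section{Integral estimates}

We begin with mass bounds that use only admissibility. For bounds of the first kind below, compare Trudinger \cite{Tr}.

\begin{lemm}\label{mass}
Let $G$ be an admissible graph over $B_{2r}(x)$, with $r\leq1$, and let $t\in\R$. Then, for $j\leq k-1$,
\begin{align*}
\int_{G\cap(B_r(x)\times\R)}\Theta\sigma_j+\int_{G\cap(B_r(x)\times[t-r,t+r])}\sigma_j\leq C(n)\,r^{N-j}.
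\end{align*}
\end{lemm}

\begin{proof}
Rescale so that $r=1$. Let $\varphi(x,t)$ have compact support in $x$, and integrate $\dv(\varphi T_j\tau)$ over $G$. We have $T_j\tau=\sigma_j\tau-T_{j-1}\nabla\Theta$ and $\<\tau,\nabla\varphi\>=\varphi_t-\Theta\varphi_\nu$. Integrating the term containing $\nabla\Theta$ by parts and using \eqref{basic} and \eqref{divT}, we find
\begin{align*}
\Big|(j+1)\int\varphi\,\Theta\sigma_{j+1}-\int\varphi_t\,\sigma_j\Big|\leq C\|\varphi\|_{C^2}\int_{\spt\varphi}\Theta(\sigma_0+\dots+\sigma_j).
\end{align*}
Now $\int_G\Theta$ is the volume of $B_2(x)$. Taking $\varphi$ independent of $t$, we bound $\int\Theta\sigma_j$ for all $j\leq k$ over smaller balls, by induction on $j$. Taking $\varphi$ bounded and nondecreasing in $t$ then gives the second bound.
\end{proof}

Next we construct the function to which De Giorgi's iteration is applied. Given $b_0>0$, say that a symmetric endomorphism $B\geq0$ of $T_\nu\Sp^N$ is \emph{spread} if it has $k+1$ eigenvalues that are at least $b_0\tr B$.

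\begin{lemm}\label{sub}
Let $P\subset\R^{N+1}$ have codimension $k+1$, and let $Y$ be a compact proper subset of the $k$-sphere $\Sp^N\cap P^\perp$. There are $a>0$ and $f\in C^\infty(\Sp^N)$ such that $f<0$ on $Y$, $f(\nu)\geq|P\nu|-\delta_0/2$, and
\begin{align*}
\tr\big(B(\nabla^2f+fI)\big)\geq a\tr B\quad\text{for every spread }B.
\end{align*}
\end{lemm}

\begin{proof}
Let $H$ be the closed hemisphere $\{s\geq0\}$ of the unit sphere of $\R\times P^\perp$, with points $(s,z)$. Then $\dim H=k+1$ and $Y\subsetneq\partial H$. Since $Y$ misses a cap, there is a diffeomorphism of $H$ onto a smooth convex body with a flat face which takes $Y$ into that face. The height above the face defines a function $h\geq0$ on $H$ which has no critical points and vanishes on $Y$. Put $b=e^{\lambda h}-2$. For large $\lambda$,
\begin{align}\label{hemi}
\tr\big(B'(\nabla^2b+bI)\big)\geq1\quad\text{on }H,\quad\text{if }B'\geq\tfrac12b_0I\text{ and }\tr B'\leq1 .
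\end{align}
Let $\Phi(s,z)$ be the extension of $s+\epsilon b$ that is homogeneous of degree one. For small $\epsilon$ we have $\Phi_s\geq1/2$. Write $\nu=(y,z)\in P\oplus P^\perp$ and define
\begin{align*}
f(y,z)=\Phi(s,z),\qquad s=\sqrt{|y|^2+\beta^2},\qquad0<\beta<1 .
\end{align*}
Then $f\geq|y|-2\epsilon$. Also $f<0$ on $Y$ once $\beta$ is small, depending on $\epsilon$.

For $\xi=(\xi_y,\xi_z)\perp\nu$, put $\Pi\xi=(\<y,\xi_y\>/s,\xi_z)$. Then $\Pi$ is a contraction into the $(k+1)$-dimensional space $(s,z)^\perp$. Since $f-\<\nu,Df\>=\Phi_s\beta^2/s\geq0$, the chain rule gives
\begin{align*}
(\nabla^2f+fI)(\xi,\xi)\geq D^2\Phi(\Pi\xi,\Pi\xi)+\tfrac14\big(|\xi|^2-|\Pi\xi|^2\big).
\end{align*}
On $(s,z)^\perp$ we have $D^2\Phi=\epsilon(1+\beta^2)^{-1/2}(\nabla^2b+bI)$.

Let $B$ be spread with $\tr B=1$. Put $B'=\Pi B\Pi^*$ and $q=1-\tr B'\geq0$. If $q\geq b_0/2$, the trace in the lemma is at least $b_0/8-C\epsilon$, which is at least $b_0/16$ for small $\epsilon$. Suppose $q<b_0/2$. On the span of the $k+1$ leading eigenvectors of $B$, the nonnegative form $I-\Pi^*\Pi$ has trace at most $q/b_0$. So $\Pi$ maps this span onto $(s,z)^\perp$, and $B'\geq(b_0-q)I$. By \eqref{hemi}, the trace in the lemma is at least $\epsilon/2$.
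\end{proof}

We can now prove the $\epsilon$-regularity theorem.

\begin{prop}\label{epsreg}
Let $P$ and $Y$ be as in Lemma \ref{sub}. There are an open set $O\supset Y$ in $\Sp^N$ and constants $\epsilon_0(n,P,Y)>0$, $\epsilon_1(n)>0$ with the following properties. Let $p=(x,t)$ and $r\leq1$, and let $G$ be an admissible graph over $B_r(x)$ with $\sigma_k=\psi$. Assume that $\psi_t\leq0$ and $r^k\psi+r^{k+1}|\bn\psi|\leq1$ on $G\cap\hB_r(p)$.
\begin{enumerate}
\item If $\sum_{j<k}r^{j-N}\int_{G\cap\hB_r(p)\cap\{\nu\notin O\}}\sigma_j\leq\epsilon_0$, then $|P\nu|\leq\delta_0$ on $G\cap\hB_{r/2}(p)$.
\item If $\sum_{j<k}r^{j-N}\int_{G\cap\hB_r(p)}\sigma_j\leq\epsilon_1$, then $G\cap\hB_{r/2}(p)=\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
Rescale so that $r=1$, and put $\mathcal Lw=\dv(T_{k-1}\nabla w)$. By \eqref{TA}, \eqref{divT} and \eqref{LTheta}, we have $\mathcal L\Theta\leq(CJ-V)\Theta$. Multiplying by $w^2/\Theta$ and integrating, we get the stability inequality
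\begin{align}\label{stab}
\int Vw^2\leq\int|\nabla w|_F^2+C\int Jw^2
\end{align}
for compactly supported $w$.

By Lemma \ref{spread} (2), $V\leq C(J+V_0)$. Hence, at points where $V\geq C_0J$ with $C_0=C_0(n)$ large, we have $V\leq CV_0$ and $\kappa_k>2$. By Lemma \ref{spread} (1), $T_{k-1}A^2$ is spread at these points, for some $b_0=b_0(n)$. Take $f$ from Lemma \ref{sub} for this $b_0$, put $O=\{f<0\}$, and write $f$ also for $f\circ\nu$. By \eqref{TA}, \eqref{divT} and \eqref{LW},
\begin{align*}
\mathcal Lf+Vf\geq\sum_iF^{ii}\kappa_i^2(\nabla^2f+fI)(e_i,e_i)-C(J+\sqrt{VJ})\geq\frac a2V-CJ .
\end{align*}
The last step is trivial at points where $V<C_0J$.

Let $s_*=\min(a/4,\delta_0/2)$ and $w=(f-s)_+$, where $0\leq s\leq s_*$. Let $\zeta$ be a cutoff function. Apply \eqref{stab} to $w\zeta$ and integrate by parts:
\begin{align*}
\int w\zeta^2(\mathcal Lw+Vw)\leq C\int Jw^2(\zeta^2+|\nabla\zeta|^2).
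\end{align*}
On $\{w>0\}$ we have $\mathcal Lw+Vw\geq\frac a4V-CJ$. As $w$ is bounded, it follows that
\begin{align*}
\int Vw\zeta^2\leq C\int_{\{w>0\}}J(\zeta^2+|\nabla\zeta|^2).
\end{align*}
By \eqref{TA}, $|\cT_1\nabla w|\leq C(J+V)$. So Lemma \ref{sobolev}, applied to $(w\zeta)^2$ with $\delta=1$, gives
\begin{align*}
\Big(\int J(w\zeta)^{\frac{2N}{N-1}}\Big)^{\frac{N-1}N}\leq C\int_{\{w>0\}}J(\zeta^2+|\nabla\zeta|^2).
\end{align*}
Put $s_l=(1-2^{-l})s_*$ and $r_l=(1+2^{-l})/2$, and let $y_l$ be the integral of $J$ over $\hB_{r_l}(p)\cap\{f>s_l\}$. Then $y_{l+1}\leq(C16^ly_l)^{N/(N-1)}$. If $y_0$ is small, then $y_l\to0$. Thus $f\leq s_*$ on $G\cap\hB_{1/2}(p)$, which proves (1).

For (2), use the same argument with $f\equiv1$ and $a=1$.
\end{proof}

Let $G_i$ be a cylindrical sequence. By Lemma \ref{mass} and \eqref{stab}, the integrals of $J$ and $V$ are locally bounded. Passing to a subsequence, let $\mathcal V$ be the limit of the measures $V\,d\cH^N$ on $G_i$. For $j\leq k-1$, let $\mu_j$ be the limit of the images of $\sigma_j\,d\cH^N$ under $p\mapsto(p,\nu(p))$. Put $\mu_k=\psi_0\mu_0$. For a subset $U$ of $M\times\R$ we abbreviate $\mu_j(U\times\Sp^N)$ to $\mu_j(U)$.

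Call a point $p$ \emph{tame} if there are a neighborhood $U$ of $p$ and a subspace $P$ of codimension $k+1$ such that $|P\nu|\leq\delta_0$ on $G_i\cap U$ for all large $i$ in the subsequence. Let $\widehat S$ be the closed set of points that are not tame.

\begin{prop}\label{dimension}
For a cylindrical sequence over $M$ with constant $\psi_0$, we have $\dim\widehat S\leq N-k-1$.
\end{prop}

\begin{proof}
Given points $p_l$ and radii $r_l\to0$, move $p_l$ to a fixed point by an isometry that preserves the frame. Then dilate the coordinates about that point by $1/r_l$. Call the resulting map $\iota_l$. The rescaled metrics and frames converge smoothly to the standard ones on $\R^{N+1}$. A \emph{blow-up} is a collection $(m_0,\dots,m_{k-1},S')$ such that, for some $p_l$ and $r_l$,
\begin{align*}
r_l^{j-N}(\iota_l\times\mathrm{id})_*\mu_j\to m_j,\qquad r_l^{k+1-N}(\iota_l)_*\mathcal V\to0,
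\end{align*}
and $S'$ is a closed subset of the limit of $\iota_l(\widehat S)$. We write $(X,\nu)$ for the points of $\R^{N+1}\times\Sp^N$.

By Lemma \ref{mass}, $m_j$ gives mass at most $Cr^{N-j}$ to each ball of radius $r$. So dilations of a blow-up about a point, with factors tending to infinity, have subsequential limits. We call them \emph{tangents}. By a diagonal argument they are again blow-ups. Similarly, the measures $m_j$ are limits of the corresponding measures of smooth rescaled graphs. Along these graphs $\sigma_k\to0$ and, by \eqref{TA}, $\int|T_{k-1}A|\to0$ locally.

Suppose $\cH^\alpha(\widehat S)>0$ for some $\alpha>N-k-1$. Recall that a closed set has positive upper $\cH^\alpha_\infty$-density at $\cH^\alpha$-almost all of its points, and that $\cH_\infty^\alpha$ is upper semicontinuous under Hausdorff convergence of compact sets \cite[\S3 and Appendix A]{Si}. Also, $r^{k+1-N}\mathcal V(\hB_r(p))\to0$ for $\cH^\alpha$-almost every $p$. Hence there is a blow-up with $\cH^\alpha(S')>0$. At almost every point of $S'$ it has a tangent with the same property. We use only such tangents.

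Among all blow-ups with $\cH^\alpha(S')>0$, choose one for which $S'$ lies in a subspace $P$ of the least possible dimension. Then $\dim P\geq N-k$, and $\cH^\alpha(S'\cap Q)=0$ for each subspace $Q\subsetneq P$. These properties pass to tangents. Let $\mathcal O=\{(X,\nu):P\nu\neq0\}$.

\medskip
\emph{Step 1. Suppose that $j=k-1$, or that $m_{j+1}(\mathcal O)=0$. Then in any tangent, $\<X,\nu\>=0$ holds $m_j$-almost everywhere on $\mathcal O$.}

We may assume that the tangent is taken at the origin. Put $s=\<X,\nu\>$ and $w=\chi(\nu)h(s)$, where $\chi,h\geq0$ are smooth and $\spt\chi\subset\{P\nu\neq0\}$. On the approximating graphs, the integral of $|T_jA|$ over $\{\nu\in\spt\chi\}$ tends to zero locally, by \eqref{TA}. Since $\nabla\nu=A+o(1)$ and $\nabla s=AX^T+o(1)(1+|A|)$, where the error in the direction $e_i$ is $o(1)(1+|\kappa_i|)$, the same is true of $|T_j\nabla w|$.

Let $\gamma\geq0$ be a smooth nonincreasing cutoff function that is constant near $0$. Integrate $\dv\big(w\,\gamma(|X|)\,T_jX^T\big)$ and pass to the limit. By \eqref{Tupper},
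\begin{align*}
\int w\,\big((N-j)\gamma+|X|\gamma'\big)\,dm_j\leq0 .
\end{align*}
Therefore $r^{j-N}\int_{\{|X|<r\}}w\,dm_j$ is nondecreasing in $r$. For $0<\theta,r<1$, let $h$ increase to the characteristic function of $\{\theta r<|s|<r\}$. Then
\begin{align*}
r^{j-N}\int_{\{|X|<r,\ |s|>\theta r\}}\chi\,dm_j\leq\int_{\{|X|<1,\ 0<|s|<r\}}\chi\,dm_j .
\end{align*}
The right side tends to zero with $r$. This proves Step 1.

\medskip
\emph{Step 2. After passing to tangents finitely many times, $m_j(\mathcal O)=0$ for all $j$.}

We use descending induction on $j$. Suppose $m_i(\mathcal O)=0$ for $j<i<k$. Let $Q\subset P$ be a subspace such that $Q\nu=0$ holds $m_j$-almost everywhere on $\mathcal O$; initially $Q=0$. Both properties pass to tangents. If $Q\neq P$, first pass to a tangent, so that the conclusion of Step 1 holds. Then pass to a tangent at a point $X_0\in S'\setminus Q$. In this second tangent, $\<X_0,\nu\>=0$ holds $m_j$-almost everywhere on $\mathcal O$. So we may replace $Q$ by $Q+\R X_0$. Eventually $Q=P$, that is, $m_j(\mathcal O)=0$.

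\medskip
We may now assume that $0\in S'$ and that $P\nu=0$ on the support of every $m_j$. Replace $P$ by a subspace of it of codimension $k+1$ in $\R^{N+1}$. Let $Y$ be the set of $\nu$ such that $(X,\nu)\in\spt\sum_jm_j$ for some $|X|\leq2$. It is a compact subset of $\Sp^N\cap P^\perp$.

\medskip
\emph{Step 3. $\dim Y\leq k-1$.}

Let $m=\sum_j\delta^{-j}m_j$. By \eqref{TA}, $|\cT_\delta A|\leq C\delta J_\delta+\delta^{1-k}|T_{k-1}A|$. So Lemma \ref{sobolev} gives in the limit
\begin{align*}
\Big(\int w^{\frac N{N-1}}dm\Big)^{\frac{N-1}N}\leq C\int\big(|D_Xw|+\delta|D_\nu w|+w\big)\,dm
\end{align*}
for smooth compactly supported $w(X,\nu)\geq0$, with $C$ independent of $\delta$. For $(X_0,\nu_0)\in\spt m$, let $v(r)>0$ be the $m$-measure of $\{|X-X_0|^2+\delta^{-2}|\nu-\nu_0|^2<r^2\}$. Then $v^{(N-1)/N}\leq C(v'+v)$ almost everywhere, and hence $v(1)\geq c$. On the other hand, $m(\{|X|\leq3\})\leq C\delta^{1-k}$. So a $2\delta$-separated subset of $Y$ has at most $C\delta^{1-k}$ points. This proves Step 3.

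\medskip
In particular, $Y$ is a proper subset of the $k$-sphere $\Sp^N\cap P^\perp$. Let $O$ be given by Proposition \ref{epsreg}. The measures $m_j$ vanish on the compact set $\{|X|\leq2,\ \nu\notin O\}$. Hence, for large $l$, Proposition \ref{epsreg} (1) applies to $G_i$ in $\hB_{r_l}(p_l)$ for all large $i$. So $\widehat S$ misses $\hB_{r_l/2}(p_l)$. This contradicts $0\in S'$.
\end{proof}

\section{Construction of cylindrical sequences}

In this section $\psi_0$ is a smooth positive function on $\overline{B_R}$, with $\psi_0\leq\binom nk$ near $\partial B_R$.

\begin{prop}\label{dirichlet}
For each $\epsilon>0$ there is an admissible $u\in C^\infty(\overline{B_R})$ with
\begin{align*}
\sigma_k(\kappa)=\psi_0(x)e^{-\epsilon u}\ \text{ in }B_R,\qquad u=0\ \text{ on }\partial B_R .
\end{align*}
\end{prop}

\begin{proof}
Constants in this proof may depend on $\epsilon$, $R$ and $\psi_0$. Let $v=\cosh R-\rho$ and $\bar u=\lambda_0v$, with $\lambda_0\geq1$. The graph of $\bar u$ is convex, and $n$ of its principal curvatures equal $\lambda_0\rho/(1+\lambda_0^2\sinh^2|x|)^{1/2}\geq1$. Hence $\sigma_k[\bar u]\geq\binom nk\geq\psi_0e^{-\epsilon\bar u}$ for large $\lambda_0$. We use the continuity method with
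\begin{align*}
\psi=\big(s\psi_0+(1-s)\sigma_k[\bar u]e^{\epsilon\bar u}\big)e^{-\epsilon t},\qquad0\leq s\leq1 .
\end{align*}
For $s=0$, $\bar u$ is a solution. Openness follows from $\psi_t<0$. By the Evans--Krylov and Schauder theories, it remains to prove an a priori $C^2$ bound.

\emph{$C^1$ bound.} The comparison principle gives $\theta v\leq u\leq\bar u$ for a small $\theta>0$. Thus $c\leq|Du|\leq C$ on $\partial B_R$. At an interior minimum of $\ln\Theta-\Lambda\rho$, \eqref{rho} and \eqref{LTheta} give
\begin{align*}
0\leq\psi_t/\Theta+(C-c\Lambda)\sigma_{k-1}+C\Lambda .
\end{align*}
Fixing $\Lambda$ large, we obtain $\Theta\geq2a$ on $G$ for some constant $a>0$.

\emph{Reduction to the boundary.} By \eqref{LTheta}, the function $\phi=-\ln(\Theta-a)$ satisfies \eqref{phi}. By Proposition \ref{pog} with $\eta=1$, it suffices to bound $A$ on $\partial G$.

\emph{Boundary bound.} We use a device of Ivochkina \cite{I}. Let $W_\alpha$ be a basis of the rotation fields of $M$ about the origin, and put $w_\alpha=\<W_\alpha,\nu\>/\Theta=-W_\alpha u$. These functions vanish on $\partial G$. By \eqref{LTheta} and \eqref{LW},
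\begin{align*}
&(w_\alpha)_i=\kappa_i\<W_\alpha-w_\alpha\partial_t,e_i\>/\Theta+O(1),\\
&Lw_\alpha+\frac2\Theta\sum_iF^{ii}\kappa_i\tau_i(w_\alpha)_i=O\big(\sigma_{k-1}+\sqrt{V_0\sigma_{k-1}}\big).
\end{align*}
We work in the collar $\{|x|\geq R/2\}$. There the tangent vectors $W_\alpha-w_\alpha\partial_t$ span a hyperplane of $TG$, uniformly. One of $e_1,e_2$ has a projection of length at least $1/\sqrt2$ on this hyperplane. So Lemma \ref{spread} (1) gives $\sum_\alpha|\nabla w_\alpha|_F^2\geq cV_0-C\sigma_{k-1}$. For a fixed index $\gamma$, the function $U=\pm w_\gamma+\sum_\alpha w_\alpha^2$ therefore satisfies
\begin{align*}
LU\geq cV_0-C\sigma_{k-1}-C\sum_iF^{ii}|\kappa_i||U_i| .
\end{align*}
Lemma \ref{spread} (2) implies $F^{ii}|\kappa_i|\leq\sigma_k+C\sqrt{V_0F^{ii}}$. Hence $LU\geq-C_1(\sigma_{k-1}+|\nabla U|+|\nabla U|_F^2)$, and $\tilde U=e^{C_1U}-1$ satisfies
\begin{align*}
L\tilde U+C_1|\nabla\tilde U|\geq-C\sigma_{k-1}.
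\end{align*}
For $h=1-e^{-\lambda v}$, \eqref{rho} gives
\begin{align*}
Lh+C_1|\nabla h|\leq\lambda e^{-\lambda v}\big(C-c\sigma_{k-1}-\lambda|\nabla v|_F^2\big).
\end{align*}
Where $\sigma_{k-1}\leq2C/c$, Lemma \ref{standard} and $\sigma_k\geq c$ give in turn $\kappa_k\geq c$, $\kappa_1\leq C$ and $F^{11}\geq c$. Also $|\nabla v|\geq c$ in the collar. So for large $\lambda$ the right side is at most $-c\sigma_{k-1}$ everywhere. The maximum principle yields $\tilde U\leq Ch$. Thus $|\nabla w_\gamma|\leq C$ on $\partial G$, which bounds $A\xi$ for unit vectors $\xi$ tangent to $\partial G$.

Finally, the restriction of $A$ to $T\partial G$ is $A'=\Theta|Du|\coth R\cdot I\geq cI$. If $\mathbf n$ is the conormal, the equation reads $A(\mathbf n,\mathbf n)\sigma_{k-1}(A')=O(1)$. This bounds the remaining entry.
\end{proof}

\begin{lemm}\label{limit}
There is a cylindrical sequence for $\psi_0$ over $B_R$, with the convergence in {\rm(ii)} holding over $\overline{B_R}$, that has the following properties. Here $\varphi$ is a smooth function near $x$ with $\nabla\varphi(x)\neq0$, and $\lambda$ is the vector of eigenvalues of $\nabla^2\varphi/|\nabla\varphi|$ on $\nabla\varphi(x)^\perp$.
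\begin{enumerate}
\item If $\delta\leq1$ and $\psi_0\geq C(n)\delta^{-k}$ on $\overline{B_\delta(x)}\subset B_R$, then $x\notin E^*$.
\item If $\varphi|_E$ has a local maximum at $x\in\overline{B_R}$ and $\lambda\in\Gamma_k$, then $\sigma_k(\lambda)\leq\psi_0(x)$.
\item If $\varphi|_{E^*}$ has a local minimum at $x\in B_R$, then $\lambda\in\Gamma_k$ and $\sigma_k(\lambda)\geq\psi_0(x)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $u$ be given by Proposition \ref{dirichlet}. Fix $i$, and divide $[0,\infty)$ into intervals of length $2i$. The sets $\{u\geq t\}$ and $\{u\leq t\}$ are monotone in $t$, and $\overline{B_R}$ is compact. So they change by more than $1/i$ in Hausdorff distance over only a bounded number of these intervals. (We regard the empty set as far from every other set.) By Lemma \ref{mass}, only a bounded number of the intervals $\mathcal I$ satisfy $\int_{G\cap(B_{R-1/i}\times\mathcal I)}\Theta J>1/i$. Both bounds are independent of $\epsilon$.

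We can thus choose $\epsilon=\epsilon_i$ and an interval of neither kind, with midpoint $t_i\geq i$, so that $\epsilon_it_i\to0$. A subsequence of $u_i=u-t_i$ is cylindrical, with $\psi_i=\psi_0e^{-\epsilon_i(t+t_i)}$.

For (1), slide the ball $\hB_\delta(x,t)$ upwards from far below $G_i$. At a first contact we would have $\psi_i\leq C\delta^{-k}$. If $C(n)$ and $i$ are large, there is therefore no contact for $t\leq1$. So $u_i>0$ on $B_\delta(x)$.

For (2), the function $\varphi-\dist(\cdot,x)^4-t^4$ has local maxima on $\{t\leq u_i\}$ at points converging to $(x,0)$. They lie on $G_i$, and they are interior points because $u_i=-t_i$ on $\partial B_R$. Compare second fundamental forms and let $i\to\infty$. The proof of (3) is the same.
\end{proof}

The same proof shows that (2) and (3) hold at all points of $D$ for any cylindrical sequence.

\section{Proof of main theorems}

Let $G_i$ be a cylindrical sequence over $M$ for a constant $\sigma>0$. Call $x\in\Sigma$ \emph{regular} if, near $x$, the set $\Sigma$ is contained in a smooth admissible hypersurface. Let $Z$ be the closed set of points of $\Sigma$ that are not regular. It does not change when we pass to a subsequence.

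\begin{lemm}\label{regular}
Let $x\in\Sigma$ and $p=(x,t_0)$.
\begin{enumerate}
\item If the curvatures of a subsequence of $G_i$ are bounded near $p$, then $x$ is regular. Moreover, near $x$, $\Sigma=\partial E$ is a smooth hypersurface with $\sigma_k(\kappa)=\sigma$.
\item If $x$ is regular, then $p$ is tame and the curvatures of $G_i$ are uniformly bounded near $p$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) By Lemma \ref{mass}, $G_i$ consists near $p$ of a bounded number of disjoint sheets. By the Evans--Krylov theorem, they subconverge smoothly. The limit sheets are admissible and have $\sigma_k=\sigma$. They are vertical by (iii). Those that pass through $p$ are tangent there. It remains to show that exactly one does, counted with multiplicity.

Otherwise, take two adjacent sheets of $G_i$ whose limits pass through $p$. Let $\mathcal W$ be the region between them over a small disc of radius $r$ in the common tangent plane. If $\mathcal W\subset\{t<u_i\}$, the limit sheets touch and both have positive mean curvature for the normals pointing out of $\mathcal W$. This contradicts the comparison of their second derivatives at $p$. Suppose $\mathcal W\subset\{t>u_i\}$. Extend $\nu$ by vertical translation to a unit vector field. Its divergence is $\sigma_1>0$. It points into $\mathcal W$ along the two sheets, while the rest of $\partial\mathcal W$ has area $O(r^{N+1})$ for large $i$. This contradicts the divergence theorem when $r$ is small.

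(2) Take $d$ and $\eta$ from Lemma \ref{cutoff}, for a hypersurface containing $\Sigma$ near $x$. For large $i$, $\eta_+$ has compact support in $G_i\cap\hB_{2r}(p)$. By \eqref{basic} and \eqref{divT},
\begin{align*}
0=\int\dv(\eta_+^2T_j\nabla\eta)\geq\int\eta_+^2\big(\theta\sigma_j-C\sigma_{j+1}-C\Theta J\big).
\end{align*}
By (iii), $\int\eta_+^2\,d\mu_j\leq C\int\eta_+^2\,d\mu_{j+1}$ for $j\leq k-1$, with $C$ independent of $r$. We have $d=0$ on $\Sigma$ and $\mu_k=\sigma\mu_0$. So Lemma \ref{mass} gives
\begin{align*}
\mu_j(\hB_{r/2}(p))\leq C\mu_0(\hB_r(p))\leq Cr^N .
\end{align*}
Thus $r^{j-N}\mu_j(\hB_r(p))\to0$ for $j\geq1$. For a cutoff function $\zeta$ we also have
\begin{align*}
\int_{G_i}\zeta|\nabla d|^2=-\int_{G_i}d\,\dv(\zeta\nabla d)\to0 .
\end{align*}
So $\nu=\pm\bn d$ on $\spt\mu_0$ near $p$. Proposition \ref{epsreg} (1) now applies in a small ball, with $Y=\{\pm\bn d(p)\}$ and any $P\perp\bn d(p)$ of codimension $k+1$. Hence $p$ is tame. Lemma \ref{tilt} and Proposition \ref{pog}, with the cutoff $\eta$, bound the curvatures near $p$.

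This argument applies to a subsequence of any subsequence, and at every point of $\Sigma\times\R$ near $p$. So the bound holds for the whole sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-estimate}]
By assumption $Z$ is compact. By Lemma \ref{regular} (2), it suffices to bound its dimension. Let
\begin{align*}
S=\{x\in M:\{x\}\times\R\subset\widehat S\}.
\end{align*}
This is a closed subset of $Z$, by Lemma \ref{regular} (2). By Proposition \ref{dimension}, $\dim S\leq N-k-2=n-k-1$. We prove that $Z=S$. Fix $R$ with $Z\subset B_{R-3}$.

\medskip
\emph{Step 1. Let $x\in Z\setminus S$. Then there is no smooth admissible hypersurface through $x$, with signed distance $d$, such that $Z\subset\{d\leq0\}$ near $x$.}

Suppose there is one. Choose $t_0$ so that $p=(x,t_0)$ is tame. Take $\eta$ from Lemma \ref{cutoff}, with $r$ so small that Lemma \ref{tilt} applies to $G_i$ in $\hB_{3r}(p)$. The compact set $\{\eta\geq0\}\cap\partial\hB_{2r}(p)$ misses $Z\times\R$. By Lemma \ref{regular} (2), the curvatures of $G_i$ are bounded on it. Since $\eta(p)>0$, Proposition \ref{pog} bounds them near $p$. By Lemma \ref{regular} (1), $x\notin Z$, a contradiction.

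\medskip
\emph{Step 2. Consider any sequence $G_i'$ given by Lemma \ref{limit}, with limit sets $E'$ and $E'^*$, such that $Z\cap E'^*=\emptyset$. Then}
\begin{align}\label{distance}
\dist(Z,E'^*)\geq c_0\min\{1,\dist(S,E'^*)\},\qquad c_0=c_0(n,R)\in(0,1).
\end{align}

Let $d$ now denote the distance to $\{t\geq u_i'\}$. Put $w=\Lambda\rho-t^2$. Since $k+1\leq N$, we can choose $\Lambda=\Lambda(n)$ so that $\bn^2w-2I\in\Gamma_{k+1}$. On $Z\times[-1,1]$, the function $d$ converges uniformly to $\dist(\cdot,E'^*)>0$ as $i\to\infty$. So, for large $i$, the maximum of $w-\ln d$ over this set is attained at a point $p=(x,t)$ with $|t|<1$. We claim that $x\in S$ or $d(p)\geq d_*(n,R)>0$. Since $w$ is bounded on this set, the claim implies \eqref{distance}.

Suppose $x\notin S$ and $d(p)$ is small. Let $q\in G_i'$ be a nearest point to $p$. Take a small piece of hypersurface tangent to $G_i'$ at $q$, with second fundamental form $A-\epsilon I\in\Gamma_k$ there. Let $\tilde\kappa$ be its principal curvatures at $q$, and let $\tilde d$ be the distance to it. Near $p$, $\tilde d$ is smooth and $\tilde d\geq d$, with equality at $p$. So $\varphi=w-\ln\tilde d$ has a local maximum on $Z\times\R$ at $p$.

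Let $b_l$ be the ordered eigenvalues of $B=-\bn^2\tilde d$ on $(\bn\tilde d)^\perp$. Along the geodesic from $q$ to $p$, the Riccati equation gives $b_l'\geq b_l^2-1\geq\max(-1,b_l-2)$. Hence, at $p$,
\begin{align*}
b_l\geq\tilde\kappa_l-d,\qquad e^{-d}b_l\geq\tilde\kappa_l-2d .
\end{align*}
The hyperplane $\Pi=(\bn\varphi)^\perp$ makes an angle $O(d)$ with $(\bn\tilde d)^\perp$. So the eigenvalues of $B|_\Pi$ are $\theta_lb_l$, where $1\geq\theta_l\geq1-Cd^2\geq e^{-d}$. Therefore $B|_\Pi+2dI\in\Gamma_k$, and
\begin{align*}
\bn^2\varphi|_\Pi\geq d^{-1}\big(B|_\Pi+2dI\big)+\big(\bn^2w-2I\big)\big|_\Pi\in\Gamma_k .
\end{align*}
At $p$ we have $\partial_t\in\Pi$ and $\varphi_{tt}\leq0$. Average $\bn^2\varphi|_\Pi$ with its image under $t\mapsto-t$, and add $-\varphi_{tt}\,dt^2$. Both operations preserve $\Gamma_k$. It follows that the level set of $\varphi(\cdot,t)$ through $x$ is admissible in $M$. This contradicts Step 1.

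\medskip
\emph{Step 3. $Z=S$.}

Suppose $x_0\in Z\setminus S$. Since $\cH^n(S)=0$, some geodesic segment $\ell$ from $x_0$ to $\partial B_{R-1}$ misses $S$. Fix $0<r_0<1/2$ with $2r_0<\dist(\ell,S)$.

Let $\epsilon>0$ be small. Cover $S$ by finitely many balls $B_{r_a}(x_a)$, with $x_a\in S$ and $\sum r_a^{n-k}\leq\epsilon$. If $k=n$, then $S$ is empty and there are no balls. Put $U_\lambda=\bigcup_aB_{\lambda r_a}(x_a)$ and $\delta=\frac12c_0\min\{1,\min_ar_a\}$. Choose a smooth $\psi_0\geq\epsilon$ which equals $\epsilon$ outside the union of $U_3$ and the $\delta$-neighborhood of $Z$. Take it so large near $Z\cup\overline{U_2}$ that Lemma \ref{limit} (1) applies at each point of this set. Let $G_i'$ be the resulting sequence, with base $\Sigma'$ and measures $\mu_j'$.

By \eqref{distance}, $\dist(Z,\Sigma')\geq2\delta$. So $\psi_0=\epsilon$ near $\Sigma'\setminus\overline{U_3}$. Lemma \ref{limit} (2), applied to $\varphi=|x|$, gives $E'\subset\overline{B_{R-2}}$.

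Let $0\leq\chi(x)\leq1$ be a Lipschitz function which vanishes on $U_4$, equals $1$ outside $U_5$, and satisfies $|\nabla\chi|\leq\sum_ar_a^{-1}1_{B_{5r_a}(x_a)}$. Let $\zeta(t)$ be a cutoff function which equals $1$ for $|t|\leq1/\epsilon$ and vanishes for $|t|\geq1+1/\epsilon$. Below, $C$ depends only on $n$ and $R$. Lemma \ref{mass} does not involve $\psi_0$. For $j\leq k-1$ and large $i$, it gives
\begin{align*}
\int_{G_i'}\sigma_j|\bn(\chi\zeta)|\leq C+\frac C\epsilon\sum_ar_a^{n-j-1}\leq C,\qquad\int\chi\zeta\,d\mu_k'=\epsilon\int\chi\zeta\,d\mu_0'\leq C .
\end{align*}
Integrate $\dv(\chi\zeta T_j\nabla\rho)$ over $G_i'$. By \eqref{divT}, \eqref{rho} and (iii),
\begin{align*}
\int\chi\zeta\,d\mu_j'\leq C\int\chi\zeta\,d\mu_{j+1}'+C .
\end{align*}
So all these integrals are at most $C$. Consequently there is $t_0$ with
\begin{align*}
\sum_{j<k}\int_{\{|t-t_0|\leq1\}}\chi\,d\mu_j'\leq C\epsilon .
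\end{align*}
For small $\epsilon$, we have $\chi=1$ within distance $r_0$ of $\ell$, and Proposition \ref{epsreg} (2) applies in $\hB_{r_0}(x,t_0)$ for every $x\in\ell$ and all large $i$. Hence $\ell$ misses $\Sigma'=E'\cap E'^*$. But $\ell$ is connected and is covered by these two closed sets. It starts in $E'$ and ends outside $E'$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-exist}]
In a suitable upper half-space model, $\Gamma=\partial\Omega$ for a bounded open $C^1$ set $\Omega\subset\R^n$. Let $\Omega^c=\partial_\infty M\setminus\Omega$, and define $s_0>0$ by $\binom nk\tanh^ks_0=\sigma$. For a round ball $\mathcal B\subset\partial_\infty M$, let $d_{\mathcal B}$ be the signed distance to the hyperplane spanning $\partial\mathcal B$, negative on the side of $\mathcal B$. All principal curvatures of $\{d_{\mathcal B}=s\}$ equal $\tanh s$. The functions
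\begin{align*}
d_+=\sup_{\mathcal B\supset\Omega^c}d_{\mathcal B},\qquad d_-=\inf_{\mathcal B\subset\Omega^c}d_{\mathcal B}
\end{align*}
are Lipschitz, and $d_+\leq d_-$.

For large $R$, choose a smooth $\psi_0\geq\sigma$ on $\overline{B_R}$ which equals $\sigma$ outside $\{d_-<s_0,\ R-3<|x|<R-1\}$. Take it so large near $\{d_-\leq s_0-1/R,\ |x|=R-2\}$ that Lemma \ref{limit} (1) applies on this set. Let $E_R$ and $E_R^*$ be the resulting limit sets. If $\mathcal B\supset\Omega^c$, then the maximum of $d_{\mathcal B}$ on $E_R$ is at most $s_0$, by Lemma \ref{limit} (2). If $\mathcal B\subset\Omega^c$, then the minimum of $d_{\mathcal B}$ on $E_R^*\cap\overline{B_{R-2}}$ is at least $s_0-1/R$, by Lemma \ref{limit} (1) and (3). Let $R\to\infty$ and take a diagonal sequence. We obtain a cylindrical sequence $G_i$ over $M$ for the constant $\sigma$, with
\begin{align}\label{barrier}
E\subset\{d_+\leq s_0\},\qquad E^*\subset\{d_-\geq s_0\}.
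\end{align}
Each point of $\Omega$ thus has a neighborhood in $M\cup\partial_\infty M$ that misses $E$. Each interior point of $\Omega^c$ has one that misses $E^*$. Since $E\cup E^*=M$, it follows that $\partial_\infty\Sigma=\Gamma$.

We claim that $Z$ is compact. Otherwise there are points $x_l=(y_l,h_l)\in Z$ with heights $h_l\to0$. By \eqref{barrier}, the Euclidean distance from $y_l$ to $\Gamma$ is at most $Ch_l$. Apply the isometries $x\mapsto(x-(y_l,0))/h_l$. As $\Gamma$ is $C^1$, the images of $\Omega^c$ subconverge to a half-space $\mathcal B_0$. So both $d_+$ and $d_-$ converge locally uniformly to $d_{\mathcal B_0}$. By Lemma \ref{regular} (1), there are arbitrarily large $i_l$ such that $G_{i_l}$ has a principal curvature greater than $l$ within distance $1/l$ of $(x_l,0)$. If $i_l$ grows fast enough, the images of $G_{i_l}$ form a cylindrical sequence. Its base is the smooth admissible hypersurface $\{d_{\mathcal B_0}=s_0\}$. This contradicts Lemma \ref{regular} (2).

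By Lemma \ref{regular}, $\Sigma\setminus Z$ is a smooth embedded admissible hypersurface with $\sigma_k(\kappa)=\sigma$, contained in $\partial E$. By Theorem \ref{theo-estimate}, $\dim Z\leq n-k-1$.

Finally, Lemma \ref{mass} shows that the measures $\mu_j$ vanish on $Z\times\R$. By Proposition \ref{epsreg} (2), their sum is positive on each neighborhood of a point of $\Sigma\times\R$. Hence $\Sigma\setminus Z$ is dense in $\Sigma$. Since $\partial E\subset\Sigma$, we conclude that $\Sigma=\partial E$.
\end{proof}

\end{document}
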